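# A new lower bound for the Faltings height via tensor products with lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stable Faltings height of a $g$-dimensional abelian variety over a number field is at least $-\frac{1+\gamma}{2}g$, where $\gamma$ is Euler's constant. In particular, Bost's bound $-\frac g2\log 2\pi$ is not asymptotically sharp. The proof replaces the abelian variety by its tensor product with a random lattice of large rank, on which theta functions interpolate almost all jets up to the order allowed by counting dimensions. We also obtain a matrix lemma involving all the slopes of the period lattices.

## 1. Introduction

Faltings' proof of the Mordell conjecture [Fal83] made the stable height $h(A)$ the basic measure of the arithmetic complexity of an abelian variety over $\overline{\mathbb Q}$. Unlike the Weil height, it takes negative values, and it is not known how negative they can be. We use Deligne's normalization throughout (see Section 2.1). As $h$ is additive in products, the natural quantity is
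$$\mathfrak h=\inf_{A\ne0}\frac{h(A)}{\dim A}=\lim_{g\to\infty}\frac1g\inf_{\dim A=g}h(A).$$

Deligne [Del85] showed that the smallest height of an elliptic curve is $-0.74875\ldots$, attained at $j=0$. The next values are studied in [Löb17, BMR18]. In arbitrary dimension, Bost [Bos96c] proved
$$h(A)\ \ge\ -\tfrac g2\log 2\pi=-0.91893\ldots\, g;$$
see also the appendix of [GR14]. To our knowledge, this constant has not been improved. Autissier's matrix lemma [Aut13] and the formula of de Jong and Shokrieh [dJS22] refine the inequality by nonnegative terms, but keep the same constant.

This leaves open whether Bost's constant equals $\mathfrak h$, that is, whether it is approached in large dimension. We answer this question in the negative.

### 1.1. Lower bounds for the height

**Theorem A.** *Every abelian variety $A$ of dimension $g$ over $\overline{\mathbb Q}$ satisfies*
$$h(A)\ \ge\ -\frac{1+\gamma}{2}\,g=-0.78860\ldots\, g .$$

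Thus $-0.7887<\mathfrak h<-0.7487$, and the interval known to contain $\mathfrak h$ shrinks from length $0.170$ to length $0.040$. We do not determine $\mathfrak h$ itself.

There is a refinement in terms of periods. The period lattice of a principally polarized complex abelian variety has $2g$ Harder–Narasimhan slopes, which we write multiplicatively (Section 2.2). They occur in reciprocal pairs, and we denote the $g$ largest by $s_1\ge\dots\ge s_g\ge1$.

**Theorem B.** *Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. Then*
$$h(A)\ \ge\ -\frac{1+\gamma}{2}\,g+\frac1{2[K:\mathbb Q]}\sum_{\sigma\colon K\hookrightarrow\mathbb C}\ \sum_{i=1}^g\bigl(s_i(A_\sigma)-1-\log s_i(A_\sigma)\bigr).$$

### 1.2. Jets of theta functions

Both theorems rest on an interpolation result. Let $L$ be a symmetric line bundle defining a principal polarization of $A$. A positive definite integral lattice $\Lambda$ of rank $r$ determines an ample line bundle $L_\Lambda$ on $A\otimes\Lambda\cong A^r$. Given $0<\kappa<1$, we put
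$$n=gr,\qquad \ell=(\det\Lambda)^{1/r},\qquad \tau=\kappa\ell n/e,\tag{1.1}$$
where $\det$ is the Gram determinant.

**Theorem C.** *Let $(A,L)$ be a principally polarized complex abelian variety and $0<\kappa<1$. There is a constant $C$ such that, for every large $r$, some positive definite integral lattice $\Lambda$ of rank $r$ has the following properties.*

1. *Every nonzero vector of $\Lambda$ has squared length greater than $\ell$.*
2. *For all large $N$, the sections of $L_\Lambda^{\otimes N}$ span a subspace of relative codimension at most $C/r$ in the space of jets of order $\lfloor N\tau\rfloor$ at a general point of $A\otimes\Lambda$.*

There are $(N\ell)^n$ sections and about $(N\tau)^n/n!$ jets, so the statement is false for $\kappa>1$.

### 1.3. The slope method and random lattices

We pass from Theorem C to heights by Bost's slope method [Bos96a]. Jets of sections have been used in this way to bound slopes of the tangent and cotangent spaces by Bost, Graftieaux [Grf01] and Gaudron [Gau19]. In general, the leading terms of sections fill only a subbundle of a symmetric power of the cotangent space, and the degree of this subbundle is hard to estimate sharply. When they fill almost all of it, the degree can be read off from the Faltings height. Replacing $A$ by $A\otimes\Lambda$ achieves this without changing $h(A)/\dim A$.

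The proof of Theorem C uses the mean value formula of Siegel and Rogers [Sie45, Rog55], as in Poltyrev's work on lattice codes [Pol94], and a trace argument in the style of Landau [Lan67]. These tools need a semistable period lattice. We remove that hypothesis by rescaling the standard basis of theta functions.

### 1.4. Guide to the paper

Section 2 collects the results we quote. In Section 3 we construct $L_\Lambda$ and choose $\Lambda$. Theorem C is proved in Section 4, Theorem A in Section 5, and Theorem B in Section 6. Section 7 compares the results with known cases.

## 2. Background on heights and lattices

### 2.1. Hermitian vector bundles and the Faltings height

For a Hermitian vector bundle over $\mathcal O_K$, we write $\deg$ for the Arakelov degree divided by $[K:\mathbb Q]$, and $\mu=\deg/\operatorname{rk}$. The average over the complex embeddings is $\operatorname{avg}_\sigma$. We use three standard facts [Bos96a, Appendix].

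- The degree is additive in short exact sequences with the induced metrics.
- If $\varphi\colon\mathcal F\to\mathcal G$ is an injection of bundles of the same rank $m$, then $\deg\mathcal F\le\deg\mathcal G+\operatorname{avg}_\sigma\log\|\wedge^m\varphi\|_\sigma$.
- If $\mathcal F_K$ is spanned by elements of $\mathcal F$ of norm at most $b$ at every embedding, then $\mu(\mathcal F)\ge-\log b$ (Hadamard's inequality).

Suppose that $A/K$ has semistable reduction, and let $\omega_A$ be the cotangent module of its Néron model along the zero section. Then $h(A)=\deg\wedge^g\omega_A$ for the norms $\|\alpha\|_\sigma^2=(2\pi)^{-g}\int_{A_\sigma}|\alpha\wedge\bar\alpha|$. Faltings' original normalization is $h(A)-\frac g2\log\pi$.

The next theorem is due to Moret-Bailly [MB85] and Bost; see [Bos96a, §4] and [Bos96b, §4].

**Theorem 2.1.** *Let $B$ be an abelian variety of dimension $n$ over a number field $K$, let $M$ be a symmetric ample line bundle on $B$, and let $x$ be a torsion point. Over the integers of a finite extension of $K$, there exist a smooth semistable group model $\mathcal B$ of $B$ and a Hermitian line bundle $\mathcal M$ extending $M$, with translation-invariant curvature, such that:*

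1. *the point $x$ extends to a section, and $\deg x^*\mathcal M=0$;*
2. *with the $L^2$-norms for the Haar probability measures, $H^0(\mathcal B,\mathcal M)$ is a semistable Hermitian vector bundle of slope*
$$-\tfrac12h(B)+\tfrac14\log\bigl(h^0(B,M)/(2\pi)^n\bigr).$$

In particular, every nonzero quotient bundle of $H^0(\mathcal B,\mathcal M)$ has at least this slope.

### 2.2. Euclidean lattices

The *slope* of a Euclidean lattice $\Gamma$ is $(\det\Gamma)^{1/\operatorname{rk}\Gamma}$. The lattice is *semistable* if no nonzero sublattice has smaller slope. We call it *balanced* if it is semistable of slope $1$. A lattice filtered with balanced graded pieces is balanced.

Every lattice has a unique *canonical filtration* by primitive sublattices whose graded pieces are semistable of strictly increasing slopes [Stu76, Gry84]. These slopes, repeated according to the ranks, are its Harder–Narasimhan slopes. Passing to the dual reverses the filtration and inverts the slopes.

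We write $\operatorname{Vor}(\Gamma)$ for the open Voronoi cell, the set of $z$ with $|z|<|z-v|$ for all nonzero $v\in\Gamma$.

Let $\Lambda\subset\mathbb R^r$ be a Haar-random lattice of determinant $1$, and let $m<r$. The Siegel–Rogers formula [Sie45, Rog55] states that, for Borel functions $f\ge0$,
$$\mathbb E\sum_{\substack{v_1,\dots,v_m\in\Lambda\\ \text{linearly independent}}}f(v_1,\dots,v_m)=\int_{(\mathbb R^r)^m}f.\tag{2.1}$$
Finally, a ball of radius $\rho$ in $\mathbb R^d$ has volume at most
$$(2\pi e\rho^2/d)^{d/2}.\tag{2.2}$$

## 3. Polarizations associated to lattices

**Convention.** The letter $C$ denotes constants depending only on $(A,L)$ and $\kappa$. The symbols $O$ and $o$ refer to $N\to\infty$ with $\Lambda$ fixed.

### 3.1. The construction

**Construction 3.1.** Let $\Lambda\subset\mathbb R^r$ be an integral lattice with basis $e_1,\dots,e_r$. On $A\otimes\Lambda\cong A^r$, set
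$$L_\Lambda=\bigotimes_i(\mathrm{pr}_i^*L)^{\langle e_i,e_i\rangle}\otimes\bigotimes_{i<j}\bigl((\mathrm{pr}_i+\mathrm{pr}_j)^*L\otimes\mathrm{pr}_i^*L^{-1}\otimes\mathrm{pr}_j^*L^{-1}\bigr)^{\langle e_i,e_j\rangle}.$$
This bundle is symmetric, and its Riemann form is the tensor product of that of $L$ with the inner product of $\Lambda$. Hence it is ample, with $h^0(L_\Lambda)=\ell^n$.

For elliptic curves these are Looijenga's line bundles [Loo76]. See [GKMP25, §4] for their description by additivity in the bilinear form.

Over $\mathbb C$, a symplectic basis gives $A=\mathbb C^g/(\mathbb Z^g+\Omega\mathbb Z^g)$ with $\Omega=X+iY$ and Riemann form $Y^{-1}$. Write $Q[p]=p^{T}Qp$, and parametrize the periods as $q-\Omega p$. The period lattice is then $\Gamma=\mathbb Z^{2g}$ with the quadratic form
$$(p,q)\longmapsto Y[p]+Y^{-1}[q-Xp].\tag{3.1}$$
The symplectic form identifies $\Gamma$ isometrically with its dual.

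### 3.2. Balancing the period lattice

Let $y_1>\dots>y_\nu>1$ be the distinct Harder–Narasimhan slopes of $\Gamma$ exceeding $1$, and put $y_{\nu+1}=1$. Let $d_j$ be the number of $i$ with $s_i\ge y_j$. Summation by parts gives
$$\sum_{j=1}^\nu(y_j-y_{j+1})d_j=\sum_{i=1}^g(s_i-1).\tag{3.2}$$

**Lemma 3.2.** *For a suitable symplectic basis, there are positive definite forms $Y'$ in $p_1,\dots,p_g$ and $Q_j$ in $p_1,\dots,p_{d_j}$ with the following properties.*

1. *We have $Y-Y'=\sum_{j=1}^\nu(y_j-y_{j+1})Q_j$, and the eigenvalues of $Y$ relative to $Y'$ are $s_1,\dots,s_g$.*
2. *The lattice $\Gamma_0=\mathbb Z^{2g}$ with the form $Y'[p]+Y'^{-1}[q-Xp]$ is balanced.*
3. *The lattice $\Gamma_j=(\mathbb Z^{d_j},Q_j)$ is balanced, and it carries the quotient metric for the projection $\pi_j\colon\Gamma_0\to\Gamma_j$, $(p,q)\mapsto(p_1,\dots,p_{d_j})$.*

*Proof.* By self-duality, the canonical filtration of $\Gamma$ has the form
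$$0=M_0\subset M_1\subset\dots\subset M_\nu\subseteq M_\nu^\perp\subset\dots\subset M_0^\perp=\Gamma,$$
where $\perp$ refers to the symplectic form. Here $\operatorname{rk}M_j=d_j$, the piece $M_{j-1}^\perp/M_j^\perp$ has slope $y_j$, and $M_\nu^\perp/M_\nu$ is balanced or zero. The $M_j$ are primitive and isotropic, so we may choose the symplectic basis with $M_j$ spanned by the first $d_j$ vectors of the $q$-basis. Then $M_j^\perp$ is defined by $p\in F_j$, where $F_j=\{p_1=\dots=p_{d_j}=0\}\subset\mathbb R^g$.

Let $V_j$ be the $Y$-orthogonal complement of $F_j$ in $F_{j-1}$, so that $\mathbb R^g=V_1\oplus\dots\oplus V_\nu\oplus F_\nu$. Define $Y'$ by keeping this sum orthogonal, dividing $Y$ by $y_j$ on $V_j$, and leaving $Y$ unchanged on $F_\nu$. Let $Q_j$ be $Y'$ composed with the projection to $V_1\oplus\dots\oplus V_j$. Statement (1) holds on each summand.

Minimizing (3.1) over $q$ removes its second term. Thus the quotient metric on $\Gamma/M_j^\perp=\mathbb Z^{d_j}$ is given by $Y$ on $V_1\oplus\dots\oplus V_j$, and for $\Gamma_0$ it is $Q_j$. In particular, passing to $\Gamma_0$ divides the form on $M_{j-1}^\perp/M_j^\perp$ by $y_j$. These pieces become balanced, which proves (3).

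The lattice $\Gamma_0$ is the period lattice of $X+iY'$, so it is again self-dual. Hence the pieces $M_j/M_{j-1}$ become balanced as well. The space $M_\nu\otimes\mathbb R$ is the annihilator of $F_\nu$, so the quotient of $Y^{-1}$ by it is the form dual to $Y|_{F_\nu}$. The metric on $M_\nu^\perp/M_\nu$ therefore depends only on $X$ and $Y|_{F_\nu}$, and does not change. This proves (2). ∎

### 3.3. Choosing the lattice

Put $\pi_0=\mathrm{id}$. For any lattice $\Lambda\subset\mathbb R^r$, with $\tau$ as in (1.1), consider the open sets
$$\mathbb B=\{z\in\Gamma_0\otimes\mathbb R^r:\pi|z|^2<\tau\},\qquad S=\{z\in\mathbb B:\pi_jz\in\operatorname{Vor}(\Gamma_j\otimes\Lambda)\text{ for }0\le j\le\nu\}.$$
Note that $\operatorname{vol}\mathbb B=\tau^n/n!$.

**Proposition 3.3.** *For every large $r$, there is an integral lattice $\Lambda\subset\mathbb R^r$ whose nonzero vectors have squared length greater than $\ell$, and for which $\operatorname{vol}S>(1-C/r)\operatorname{vol}\mathbb B$.*

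*Proof.* First take $\Lambda$ Haar-random of determinant $1$, and $z$ uniform in $\mathbb B$. View $z$ as a $2g\times r$ matrix in orthonormal coordinates. Its direction is distributed like that of a standard Gaussian matrix $\xi$. The entries of $\xi\xi^T/r$ have mean $\delta_{ij}$ and variance at most $2/r$. By Chebyshev's inequality, outside an event of probability $C/r$ we have
$$\|z\|_{\mathrm{op}}^2\le\kappa^{-1/2}\frac{|z|^2}{2g}\le\frac{\kappa^{1/2}r}{2\pi e}.\tag{3.3}$$
Fix such a $z$ and an index $j$. Since $\pi_j$ is a metric quotient, $\|\pi_jz\|_{\mathrm{op}}\le\|z\|_{\mathrm{op}}$.

Suppose that $|\pi_jz-v|\le|\pi_jz|$ for some nonzero $v\in\Gamma_j\otimes\Lambda$. Let $M\subset\Gamma_j$ be the smallest primitive sublattice with $v\in M\otimes\Lambda$, and let $m$ be its rank. In a basis of $M$, the vector $v$ is a linearly independent $m$-tuple in $\Lambda$. The orthogonal projection $z_M$ of $\pi_jz$ to $M\otimes\mathbb R^r$ satisfies
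$$|z_M-v|^2\le|z_M|^2\le m\|z\|_{\mathrm{op}}^2 .$$
By (2.2) and (3.3), this confines $v$ to a ball of volume at most $\kappa^{mr/4}$. The map $(\mathbb R^r)^m\to M\otimes\mathbb R^r$ has Jacobian $(\det M)^{r/2}$. For $r>2g$, formula (2.1) therefore gives
$$\mathbb P_\Lambda\bigl(\pi_jz\notin\operatorname{Vor}(\Gamma_j\otimes\Lambda)\bigr)\le\kappa^{r/4}\sum_M(\det M)^{-r/2}.$$
A primitive $M$ is determined by its Plücker vector in the lattice $\wedge^m\Gamma_j$, which has squared length $\det M$. So the sum converges for large $r$. It does not increase with $r$, because $\Gamma_j$ is balanced.

It follows that the expectation of $1-\operatorname{vol}S/\operatorname{vol}\mathbb B$ is at most $C/r$. By (2.1) with $m=1$, the probability that $\Lambda$ has a nonzero vector of length at most $1$ tends to zero. Markov's inequality now gives a lattice of determinant $1$ with both required properties, after enlarging $C$.

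Both properties are invariant under scaling. They are also open in $\Lambda$, the second by Fatou's lemma. We may thus perturb the Gram matrix to a rational one and clear denominators. ∎

## 4. Jets of theta functions

In this section we work over $\mathbb C$, in the basis of Lemma 3.2, with an integral lattice $\Lambda\subset\mathbb R^r$. Put
$$t=\lfloor N\tau\rfloor,\qquad D_N=\binom{t+n}{n}\sim N^n\operatorname{vol}\mathbb B .$$
Let $R_N$ be the maximal rank of the map from $H^0(L_\Lambda^{\otimes N})$ to the $D_N$-dimensional space of $t$-jets at a point. It is attained on a nonempty Zariski open set.

### 4.1. The Zak transform

Identify $\mathbb R^n$ with $(\mathbb R^r)^g$. For a symmetric $g\times g$ matrix $Q$, write $Q[u]=\sum Q_{ij}\langle u_i,u_j\rangle$. Let $\Lambda_N=N^{-1}(\Lambda^*)^g$, with covolume $v_N$, and let $I_N=\Lambda_N/\Lambda^g$, a set with $(N\ell)^n$ elements. The functions
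$$\vartheta_c(\zeta)=\sum_{u\in c+\Lambda^g}e^{\pi iN\Omega[u]+2\pi iN\langle u,\zeta\rangle},\qquad c\in I_N,$$
form a basis of the sections of a translate of $L_\Lambda^{\otimes N}$. For the metric $|\vartheta(\Omega a+\beta)|\,e^{-\pi NY[a]}$, where $a,\beta\in\mathbb R^n$, they are orthogonal, with a common $L^2$-norm proportional to $N^{-n/4}$ [BL04, Chapter 3].

For a continuous, rapidly decreasing function $f$ on $\mathbb R^n$, the Zak transform $Zf=Z_{a,\beta}f\in\mathbb C^{I_N}$ is
$$Zf(c)=v_N^{1/2}\sum_{u\in a+c+\Lambda^g}f(u)\,e^{2\pi iN\langle u,\beta\rangle}.$$
Let $\mathcal P_t$ be the space of complex polynomials of degree at most $t$ on $\mathbb R^n$. For $P\in\mathcal P_t$, termwise differentiation gives
$$Z\bigl(Pe^{\pi iN\Omega[\cdot]}\bigr)(c)=v_N^{1/2}\,e^{\pi iN(\Omega[a]+2\langle a,\beta\rangle)}\,\Bigl(P\bigl(a+\tfrac{\partial}{2\pi iN}\bigr)\vartheta_c\Bigr)(\Omega a+\beta).\tag{4.1}$$
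Hence the rank of the jet map at $\Omega a+\beta$ is the dimension of $Z(\mathcal P_t\,e^{\pi iN\Omega[\cdot]})$.

For $z=(p,q)\in\mathbb R^{2n}$, put $T_zf(u)=e^{2\pi iN\langle q,u\rangle}f(u-p)$. In the rest of this section, $\mathbb E$ is the average over $a$ and $\beta$, each ranging over a fundamental domain of $\Lambda_N$.

**Lemma 4.1.** *We have $\mathbb E\|Zf\|^2=\|f\|_{L^2}^2$. For Schwartz functions $f$ and $f'$,*
$$\mathbb E\,|\langle Zf,Zf'\rangle|^2=\sum_{\lambda\in\Lambda^g\times\Lambda^g}|\langle f,T_\lambda f'\rangle|^2 .$$

*Proof.* By definition,
$$\langle Zf,Zf'\rangle=\sum_{p\in\Lambda^g}e^{2\pi iN\langle p,\beta\rangle}\;v_N\sum_{u\in a+\Lambda_N}f(u)\overline{f'(u-p)} .$$
The dual of $\Lambda_N$ is $N\Lambda^g$. So averaging over $\beta$ leaves only $p=0$, and averaging over $a$ gives the first claim. Poisson summation turns the right-hand side into
$$\sum_{p,q\in\Lambda^g}e^{2\pi iN(\langle p,\beta\rangle+\langle q,a\rangle)}\langle f,T_{(p,q)}f'\rangle .$$
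The second claim is now Parseval's identity. ∎

### 4.2. Changing the period matrix

Let $\delta_j(u)$ be the $Q_j$-distance from $(u_1,\dots,u_{d_j})$ to $\Gamma_j\otimes\Lambda=\Lambda^{d_j}$. Define
$$W(u)=\exp\Bigl(\pi N\sum_{j=1}^\nu(y_j-y_{j+1})\,\delta_j(u)^2\Bigr),\qquad w(u)=W(u)\,e^{-\pi N(Y-Y')[u]}.$$
The function $W\ge1$ is continuous and $\Lambda^g$-periodic. We have $\delta_j(u)^2\le Q_j[u]$, with equality on the Voronoi cell. By Lemma 3.2(1), it follows that
$$0<w\le1,\qquad\text{and } w=1\text{ near }p\text{ whenever }(p,q)\in S.\tag{4.2}$$
The neighbourhood of $p$ does not depend on $N$.

Let $\psi$ be the $L^2$-normalization of $e^{\pi iN(X+iY')[u]}$, and put $J=\mathcal P_t\,\psi$. Then $w\psi$ is a constant multiple of $We^{\pi iN\Omega[\cdot]}$. Since $W$ is periodic,
$$Z(wP\psi)(c)=\psi(0)\,W(a+c)\;Z\bigl(Pe^{\pi iN\Omega[\cdot]}\bigr)(c).\tag{4.3}$$
An invertible diagonal matrix does not change ranks, so $\dim Z(wJ)\le R_N$ for all $a$ and $\beta$.

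Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^n)$ onto $J$, and let $\psi_z=T_z\psi$. With $|\cdot|$ the norm of $\Gamma_0\otimes\mathbb R^r$, we have
$$|\langle\psi_z,\psi_{z'}\rangle|^2=e^{-\pi N|z-z'|^2},\qquad\|\Pi\psi_z\|^2=e^{-\pi N|z|^2}\sum_{k\le t}\frac{(\pi N|z|^2)^k}{k!}.\tag{4.4}$$
Indeed, multiplication by $e^{-\pi iNX[u]}$ and a linear change of variables reduce these identities to the case $X=0$, $Y'=1$, $N=1$. There they are the usual expansion of coherent states in Hermite functions [Fol89, Chapter 1].

### 4.3. The rank estimate

**Proposition 4.2.** *We have $R_N\ge N^n\operatorname{vol}S-o(N^n)$.*

*Proof.* Consider the positive semidefinite operator
$$G=N^n\int_S(Z\psi_z)(Z\psi_z)^*\,dz$$
on $\mathbb C^{I_N}$. By Lemma 4.1, $\mathbb E\operatorname{tr}G=N^n\operatorname{vol}S$. The translates of $S$ by $\Gamma_0\otimes\Lambda=\Lambda^g\times\Lambda^g$ are disjoint, as $S$ lies in the Voronoi cell. Lemma 4.1 and (4.4) thus give
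$$\mathbb E\operatorname{tr}G^2=N^{2n}\int_S\int_S\sum_\lambda e^{-\pi N|z-z'-\lambda|^2}dz'\,dz\ \le\ N^n\operatorname{vol}S .$$

Let $E$ be the orthogonal projection onto $Z(wJ)$. Its rank is at most $R_N$, so $\operatorname{tr}(EG)\le(R_N\operatorname{tr}G^2)^{1/2}$. Since $1-E$ kills $Z(w\Pi\psi_z)$, we also have
$$\operatorname{tr}((1-E)G)\le N^n\int_S\|Z(\psi_z-w\Pi\psi_z)\|^2dz.$$
Adding these inequalities and averaging yields
$$N^n\operatorname{vol}S\le(R_NN^n\operatorname{vol}S)^{1/2}+N^n\int_S\|\psi_z-w\Pi\psi_z\|^2\,dz .$$

It remains to show that the last integral tends to zero. Because $0<w\le1$,
$$\|\psi_z-w\Pi\psi_z\|\le\|(1-w)\psi_z\|+\|(1-\Pi)\psi_z\|\le2 .$$
Fix $z=(p,q)\in S$. The Gaussian density $|\psi_z|^2$ concentrates at $p$, so the first term tends to zero by (4.2). By (4.4), the square of the second term is the probability that a Poisson variable of mean $\pi N|z|^2$ exceeds $t$. This tends to zero because $\pi|z|^2<\tau$. Dominated convergence finishes the proof. ∎

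*Proof of Theorem C.* Take $\Lambda$ from Proposition 3.3. Since $D_N\sim N^n\operatorname{vol}\mathbb B$, Proposition 4.2 gives $R_N\ge(1-C/r)D_N$ for all large $N$. ∎

## 5. The lower bound for the height

Let $(A,L)$ be principally polarized over a number field $K$, with semistable reduction and $L$ symmetric. Fix $\kappa$ and a large $r$. Apply Theorem C at one embedding of $K$ to obtain $\Lambda$, and put $B=A\otimes\Lambda$.

Torsion points are Zariski dense. So for large $N$, there is a torsion point $x$ at which the jet map of $L_\Lambda^{\otimes N}$ has rank $R_N\ge(1-C/r)D_N$. Apply Theorem 2.1 to $(B,L_\Lambda^{\otimes N},x)$, and let $\mathcal H=H^0(\mathcal B,\mathcal M)$. The field of definition may grow with $N$. This is harmless, since degrees are normalized and only finitely many complex varieties $B_\sigma$ occur.

### 5.1. The degree of the space of jets

By translation, the cotangent module of $\mathcal B$ along $x$ is the base change $\mathcal E$ of $\omega_A\otimes\Lambda^*$. Give it the norms dual to the Riemann forms of $L_\Lambda$. In orthonormal coordinates $\zeta_1,\dots,\zeta_n$, the torus $B_\sigma$ has volume $\ell^n$. Hence $d\zeta_1\wedge\dots\wedge d\zeta_n$ has squared norm $(\ell/\pi)^n$ for the metric defining $h(B)$. As $h(B)=rh(A)$, we get
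$$\mu(\mathcal E)=\frac{h(A)}g+\frac12\log\frac\ell\pi .\tag{5.1}$$

View $\mathcal S_k=\operatorname{Sym}^k\mathcal E$ as a module of homogeneous polynomials, with the norms
$$\|P\|_\sigma^2=N^n\int_{\mathbb C^n}|P(\zeta)|^2e^{-\pi N|\zeta|^2}d\zeta .$$
The monomials $\zeta^\alpha$ are orthogonal, with squared norms $\alpha!/(\pi N)^{|\alpha|}$. Write $H_m=1+\frac12+\dots+\frac1m$.

**Lemma 5.1.** *We have*
$$\lim_{N\to\infty}\frac1{N\tau D_N}\sum_{k\le t}\deg\mathcal S_k=\frac n{n+1}\Bigl(\frac{h(A)}g+\frac12H_{n+1}-\frac12\log\frac{\kappa n}e\Bigr).$$
*As $r\to\infty$, the right-hand side tends to $\frac{h(A)}g+\frac{1+\gamma}2-\frac12\log\kappa$.*

*Proof.* The determinant of $\operatorname{Sym}^k\mathcal E$ is the power of $\det\mathcal E$ with exponent $k\operatorname{rk}(\mathcal S_k)/n$. Comparing norms gives
$$\sum_{k\le t}\deg\mathcal S_k=\sum_{|\alpha|\le t}\Bigl(|\alpha|\,\mu(\mathcal E)-\frac12\log\frac{\alpha!}{(\pi N)^{|\alpha|}}\Bigr).$$
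Write $\alpha=N\tau\xi$. By Stirling's formula and (5.1), the summand is
$$N\tau\sum_{i=1}^n\xi_i\Bigl(\frac{h(A)}g+\frac12-\frac12\log\frac{\tau\xi_i}\ell\Bigr)+O(\log N).$$
The points $\xi$ equidistribute in the simplex $\{\xi_i\ge0,\ \sum\xi_i\le1\}$. There $\xi_i$ has mean $1/(n+1)$, and $\xi_i\log\xi_i$ has mean $(1-H_{n+1})/(n+1)$. Substituting $\tau/\ell=\kappa n/e$ gives the formula. The last claim follows from $H_{n+1}-\log n\to\gamma$. ∎

### 5.2. The slope inequality

Let $\mathcal H_k\subset\mathcal H$ be the saturated submodule of sections vanishing to order at least $k$ at $x$. Since $\mathcal B$ is smooth, taking leading terms defines injections
$$\varphi_k\colon\mathcal H_k/\mathcal H_{k+1}\longrightarrow\mathcal S_k\otimes x^*\mathcal M .$$
Their ranks $r_k$ satisfy $\sum_{k\le t}r_k=R_N$. Put
$$\Delta_\sigma=\sum_{k\le t}\log\|\wedge^{r_k}\varphi_k\|_\sigma .$$

**Proposition 5.2.** *We have*
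$$\sum_{k\le t}\deg\mathcal S_k+\operatorname{avg}_\sigma\Delta_\sigma\ \ge\ -C\,\frac{\log r}r\,N\tau D_N-O(D_N).$$

*Proof.* Write the saturation of the image of $\varphi_k$ as $\mathcal F_k\otimes x^*\mathcal M$. By Theorem 2.1, the bundle $\mathcal H$ is semistable, its slope is bounded below independently of $N$, and $\deg x^*\mathcal M=0$. Therefore
$$-O(D_N)\le\deg(\mathcal H/\mathcal H_{t+1})\le\sum_{k\le t}\bigl(\deg\mathcal S_k-\deg(\mathcal S_k/\mathcal F_k)\bigr)+\operatorname{avg}_\sigma\Delta_\sigma .$$

We bound the degrees of the quotients from below. Banaszczyk's transference theorem [Ban93, Theorem 2.1] states that the successive minima satisfy $\lambda_1(\Lambda)\lambda_r(\Lambda^*)\le r$. By Theorem C(1), $\Lambda^*$ thus contains $r$ independent vectors of length at most $r\ell^{-1/2}$. Tensor them with a fixed finite generating set of $\omega_A$. This gives elements of $\mathcal E$ of squared norm at most $Cr^2/\ell$ that span its generic fibre.

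The squared norm in $\mathcal S_k$ of a product of $k$ linear forms is $(\pi N)^{-k}$ times the permanent of their Gram matrix. For $k\le t$, the generic fibre of $\mathcal S_k$ is therefore spanned by integral elements of squared norm at most
$$\frac{k!}{(\pi N)^k}\Bigl(\frac{Cr^2}\ell\Bigr)^k\le\Bigl(\frac{Cr^2\tau}\ell\Bigr)^k\le(Cr^3)^{k}.$$
The same holds for $\mathcal S_k/\mathcal F_k$. Hadamard's inequality gives
$$\deg(\mathcal S_k/\mathcal F_k)\ge-C\,N\tau\,(\operatorname{rk}\mathcal S_k-r_k)\log r .$$
The coranks add up to $D_N-R_N\le CD_N/r$, and the proposition follows. ∎

**Lemma 5.3.** *Uniformly in $k\le t$ and $\sigma$, we have $\|\varphi_k\|_\sigma=O(N^{n/2})$. Hence $\Delta_\sigma\le O(D_N\log N)$.*

*Proof.* The curvature of $\mathcal M$ is translation-invariant. A section $s\in\mathcal H_{k,\sigma}$ thus lifts to an entire function $f$ with $\|s(x+\zeta)\|=|f(\zeta)|e^{-\pi N|\zeta|^2/2}$, and $\varphi_k(s)$ is the homogeneous part $P$ of $f$ of degree $k$.

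Let $U$ be the ball $\pi|\zeta|^2<2\tau$. For the probability density proportional to $|P|^2e^{-\pi N|\zeta|^2}$, the mean of $\pi|\zeta|^2$ is $(k+n)/N$. This is at most $4\tau/3$ for large $N$, so $U$ has mass at least $1/3$. Homogeneous parts of different degrees are orthogonal on $U$. Hence
$$\|P\|^2\le3N^n\int_U|f|^2e^{-\pi N|\zeta|^2}d\zeta .$$
The map $U\to B_\sigma$ has fibres of bounded size, so the integral is $O(\|s\|_{L^2}^2)$. ∎

*Proof of Theorem A.* The variety $(A\times A^\vee)^4$ has a principal polarization [Zar85], and $h(A^\vee)=h(A)$ by [Ray85, Corollaire 2.1.3]. We may therefore assume that $A$ is as above.

Divide the inequality of Proposition 5.2 by $N\tau D_N$ and apply Lemma 5.3. Let $N\to\infty$ and then $r\to\infty$. Lemma 5.1 gives
$$\frac{h(A)}g+\frac{1+\gamma}2-\frac12\log\kappa\ \ge\ 0 .$$
Now let $\kappa\to1$. ∎

## 6. The matrix lemma

We keep the setting of Section 5. At an embedding where the period lattice is unstable, the factor $W$ in (4.3) improves Lemma 5.3.

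**Proposition 6.1.** *Uniformly in $\sigma$, and with $s_i=s_i(A_\sigma)$,*
$$\frac{\Delta_\sigma}{N\tau D_N}\le\frac1{2g}\sum_{i=1}^g\Bigl(\log s_i-\kappa^{4g-1}\bigl(1-\tfrac Cr\bigr)(s_i-1)\Bigr)+o(1).$$

*Proof.* We apply Sections 4.1 and 4.2 to $A_\sigma$. These hold for every integral lattice $\Lambda$. Let $x$ correspond to $\Omega a+\beta$.

*Changing the norm.* Define $\varphi_k'$ and $\Delta'_\sigma$ like $\varphi_k$ and $\Delta_\sigma$, using $Y'^{-1}$ in place of $Y^{-1}$ for the norm on $\mathcal S_{k,\sigma}$. Choose coordinates $\zeta_{ij}$, with $i\le g$ and $j\le r$, that diagonalize both forms. By Lemma 3.2(1), the old norm of $\zeta^\alpha$ is $\prod s_i^{\alpha_{ij}/2}\ge1$ times the new one. Taking the product over all $|\alpha|\le t$ gives
$$\Delta_\sigma\le\Delta'_\sigma+\frac{N\tau D_N}{2g}\sum_i\log s_i .\tag{6.1}$$

*Passing to the Zak transform.* Give $\mathcal P_t$ the norm $\|P\psi\|_{L^2}$. Define $\Phi\colon\mathcal P_t\to\mathcal H_\sigma^*$ by
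$$\Phi(P)(\vartheta)=e^{-\pi NY[a]}\Bigl(P\bigl(a+\tfrac\partial{2\pi iN}\bigr)\vartheta\Bigr)(\Omega a+\beta).$$
In coordinates where $Y'=1$, the orthonormal Hermite polynomial of index $\alpha$ and degree $k$ has leading term $(4\pi N)^{k/2}u^\alpha/\sqrt{\alpha!}$. On $\mathcal H_{k,\sigma}$, it acts as $\partial^\alpha/\sqrt{\alpha!\,(\pi N)^k}$ up to a phase. These functionals are the coordinates of $\varphi'_k$ in an orthonormal basis. Thus the transpose of $\Phi$ is block triangular with diagonal blocks $\varphi'_k$, and
$$\Delta'_\sigma\le\log\|\wedge^{R_N}\Phi\|.$$
By (4.1) and (4.3), up to a scalar of size $N^{O(1)}$, the map $\Phi$ is $P\mapsto Z(wP\psi)$ followed by the diagonal matrix with entries $W(a+c)^{-1}$.

For the orthonormal Hermite functions $f_\alpha$ attached to $\psi$, Mehler's formula [Fol89, Chapter 1] reads
$$\sum_\alpha\eta^{|\alpha|}|f_\alpha(u)|^2=\psi(0)^2(1-\eta^2)^{-n/2}\exp\Bigl(-2\pi N\,\frac{1-\eta}{1+\eta}\,Y'[u]\Bigr).$$
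Take $\eta=1-1/N$, so that $\eta^{-t}=O(1)$. Then every unit vector $f\in J$ satisfies $|f(u)|\le N^{O(1)}e^{-\pi Y'[u]/2}$. As $w\le1$, it follows that $\|Z(wf)\|\le N^{O(1)}$, uniformly in $a$ and $\beta$. Consequently
$$\Delta'_\sigma\le-\min_{I\subset I_N,\ \#I=R_N}\ \sum_{c\in I}\log W(a+c)+O(D_N\log N).\tag{6.2}$$

*Counting small weights.* Call $c$ exceptional if $\delta_j(a+c)^2<\kappa^{4g}\ell d_jr/(2\pi e)$ for some $j$. The points $a+c$ equidistribute in $\mathbb R^n/\Lambda^g$, uniformly in $a$. By (2.2), there are at most $(g\kappa^{2n}+o(1))(N\ell)^n$ exceptional $c$. On the other hand, Stirling's formula gives $D_N\ge(N\ell)^n\kappa^n/(e\sqrt n)$. So for large $N$, at most $CD_N/r$ elements are exceptional.

For the remaining $c$, equation (3.2) gives
$$\log W(a+c)\ \ge\ \frac{\kappa^{4g}N\ell r}{2e}\sum_i(s_i-1)=\kappa^{4g-1}\,\frac{N\tau}{2g}\sum_i(s_i-1).$$
Since $W\ge1$ and $R_N\ge(1-C/r)D_N$, the claim follows from (6.1) and (6.2). ∎

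*Proof of Theorem B.* Both sides are unchanged by a finite extension of $K$, so we may work in the setting of Section 5. Insert Proposition 6.1 into Proposition 5.2 and use Lemma 5.1. Let $N\to\infty$, then $r\to\infty$, and finally $\kappa\to1$. ∎

## 7. Examples

**Example 7.1.** Let $A$ be an elliptic curve with potentially good reduction everywhere. At each embedding, take $\Omega$ in the standard fundamental domain, and put $y=\operatorname{Im}\Omega$ and $q=e^{2\pi i\Omega}$. Then $s_1=\max(1,y)$, and $h(A)$ is the average of
$$\frac\pi6\,y-\frac12\log y-\frac12\log4\pi-2\sum_{m\ge1}\log|1-q^m| .$$
For $y\ge1$, the corresponding term in Theorem B is $\frac12y-\frac12\log y-1-\frac\gamma2$. The coefficients of $y$ are $0.523\ldots$ and $0.5$, and the constant terms are $-1.265\ldots$ and $-1.288\ldots$. The same comparison holds for the powers of $A$, so Theorem B is close to optimal in every dimension.

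**Example 7.2.** If $\rho_\sigma$ is the length of a shortest nonzero period of $A_\sigma$, then $s_1\ge\rho_\sigma^{-2}$. With $m_\sigma=\max(1,\rho_\sigma^{-2})$, Theorem B gives
$$\operatorname{avg}_\sigma\,(m_\sigma-1-\log m_\sigma)\le2h(A)+(1+\gamma)g .$$
Autissier's matrix lemma [Aut13] has the optimal coefficient $\pi/6$ in place of our $1/2$, so it is stronger than this inequality when $\rho_\sigma$ is very small. When all $\rho_\sigma^2\ge\pi/(3g)$, it reduces to Bost's bound.

We end with the question that Theorem A leaves open.

**Question 7.3.** Is $\mathfrak h$ equal to the height of the elliptic curve with $j=0$?
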